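\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\bA}{\mathbf{A}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\sJ}{\mathscr{J}}
\newcommand{\sO}{\mathscr{O}}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\mld}{mld}
\DeclareMathOperator{\ord}{ord}

\begin{document}
\title{Minimal log discrepancies with isolated negative part}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the ACC for minimal log discrepancies of sub-pairs whose negative part is concentrated at finitely many points, on a fixed threefold and on a fixed variety of any dimension with isolated singularities. On a smooth variety the condition on the negative part is also necessary.
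\end{abstract}

\maketitle

\section{Introduction}
Shokurov \cite{Sh} reduced the termination of flips to two properties of minimal log discrepancies, the lower semi-continuity and the ascending chain condition (ACC). A proof of the first has recently been given by Landi \cite{La}. Kawakita established the second on smooth threefolds \cite{K1} and then on every fixed normal threefold \cite{K2}. Chen and Lin \cite{CL} let the threefold move in a bounded family. They also proved the ACC for sub-pairs in any dimension, provided that both the positive and the negative part have bounded degree.

This paper extends Kawakita's theorem to sub-pairs with no bound on the positive part, and to higher dimensions. For a pair $(X,\Delta)$, a non-zero ideal sheaf $\fb$ and a real number $s\ge0$, put
\[
a_E(X,\Delta,\fb^{-s})=a_E(X,\Delta)+s\ord_E\fb,
\]
and let $\mld_\eta(X,\Delta,\fb^{-s})$ be the associated minimal log discrepancy at a scheme-theoretic point $\eta$. We write $\Delta\in I$ when the coefficients of $\Delta$ lie in $I$, and abbreviate the descending chain condition to DCC.

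\begin{theorem}\label{thm:main}
Let $X$ be a normal variety which is a threefold or has only isolated singularities, and let $\fb$ be an ideal sheaf with finite cosupport. Let $I\subset\bR_{>0}$ satisfy the DCC and let $J\subset\bR_{\ge0}$ satisfy the ACC\@. Then the set
\[
\{\mld_\eta(X,\Delta,\fb^{-s})\mid\eta\in X,\ \textup{$(X,\Delta)$ a pair},\ \Delta\in I,\ s\in J\}
\]
satisfies the ACC\@. The same holds when $(X,\fb)$ moves in a bounded family.
\end{theorem}

The case $\dim X=3$, $J=\{0\}$ recovers \cite[theorem~1.1]{K2} and \cite[theorem~1.3]{CL}. The case $s>0$ lies outside the usual theory. Lower semi-continuity fails there, since $\mld_x(X,\fm_x^{-s})=\dim X+s$ at a smooth point. The invariant can be finite where $X$ is not log canonical. It also includes the Mather minimal log discrepancy on an isolated $\bQ$-Gorenstein singularity of index $r$: take $s=1/r$ and define $\fb$ by the image of $(\Omega_X^{\dim X})^{\otimes r}\to\sO_X(rK_X)$.

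The hypothesis on $\fb$ cannot be weakened.

\begin{theorem}\label{thm:sharp}
Let $\fb$ be a non-zero ideal sheaf on a smooth variety $X$ and let $s>0$. The set $\{\mld_\eta(X,\Delta,\fb^{-s})\mid\eta\in X,\ \Delta\in I\}$ satisfies the ACC for every DCC set $I\subset\bR_{>0}$ if and only if $\fb$ has finite cosupport.
\end{theorem}

We also obtain versions for sub-pairs of the boundedness of computing divisors conjectured in \cite{MN} and of Musta\c{t}\u{a}'s ideal-adic semi-continuity. The latter is uniform in the variety and in the negative part.

\begin{theorem}\label{thm:bound}
Let $X$, $\fb$, $I$, $J$ be as in Theorem~\textup{\ref{thm:main}}. Fix a closed point $x\in X$ and a resolution $Z_0\to X$. Then there is an integer $l$ such that every non-negative $\mld_x(X,\Delta,\fb^{-s})$ with $\Delta\in I$ and $s\in J$ is computed by a divisor $E$ with $a_E(Z_0)\le l$.
\end{theorem}

\begin{theorem}\label{thm:adic}
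For a positive integer $n$ and a positive rational number $r$, there is an integer $l$ with the following property. Let $V$ be a non-zero effective divisor on a smooth $n$-fold $Z$ and let $B\ge-V$ be an $\bR$-divisor supported on $V$. If non-zero regular functions $f$ and $g$ are congruent modulo $\sO_Z(-lV)$, then
\[
\mld_V(Z,B+r\dv f)=\mld_V(Z,B+r\dv g).
\]
\end{theorem}

One would like Theorem~\ref{thm:main} for every normal variety. Our method does not reach non-isolated singularities in dimension at least four, nor the ACC conjecture for unbounded singularities.

The proof runs as follows. We pass to a resolution on which the crepant boundary is effective away from finitely many fibres. A generic limit along such a fibre reduces Theorems~\ref{thm:main} and~\ref{thm:bound} to Theorem~\ref{thm:adic}. For the latter, we cut the arc space into polydiscs on which the order of the negative part is constant. This leaves a problem about the contact loci of one function in $k[x_1,\ldots,x_n][[t]]$.

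We solve that problem first in a finite-dimensional family of polynomials. The tool is the principal ideal theorem on jet spaces, as used by Ein, Musta\c{t}\u{a} and Yasuda \cite{EMY}. Our contact loci are not cones, so the point at which to apply it must be found otherwise. Curve selection in a valued field provides it. We then reduce a power series to a polynomial by Weierstrass division, one variable at a time. This induction is modelled on the work of Phong and Sturm \cite{PS} on the stability of integrals. We use neither the minimal model program nor the results of \cite{CL}, \cite{K1}, \cite{K2}, \cite{La}.

\section{Preliminaries}
The ground field $k$ is algebraically closed of characteristic zero. After extending it, we assume that it is uncountable. A \textit{pair} $(X,\Delta)$ has $X$ normal, $\Delta\ge0$ and $K_X+\Delta$ $\bR$-Cartier. A \textit{valuation} on $X$ means a positive integral multiple $w=q\ord_E$ of the order along a divisor over $X$. Log discrepancies are extended to valuations linearly, and we put $A(w)=qa_E(Z)$ on a smooth variety $Z$. We define $\mld_\eta$ and $\mld_V$ as the infima over the valuations with centre $\eta$ and with centre in $V$ respectively. They are non-negative or $-\infty$. A family or sequence of geometric objects is \textit{bounded} if its members are fibres of one such object over a base of finite type.

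Put $O=k[[t]]$ and $K=k((t))$. For a smooth $O$-scheme $W$ of finite type, a \textit{cylinder} in $W(O)$ is the inverse image of a constructible subset of some jet space $W(O/t^l)$. Its codimension is measured in that jet space, and the empty set has infinite codimension. Since $k$ is uncountable, a countable cover of a cylinder by cylinders has a finite subcover; see \cite[section~2]{DL}. For non-zero ideal sheaves $\fa$, $\fa_j$ on a smooth variety and non-negative integers $\nu_j$ which are not all zero, \cite[theorem~2.1]{ELM} gives
\begin{equation}\label{eqn:ELM}
\begin{split}
&\codim\{\gamma\mid\ord_\gamma\fa_j=\nu_j\text{ for all $j$},\ \ord_\gamma\fa\ge m\}\\
&\qquad=\min\{A(w)\mid w(\fa_j)=\nu_j\text{ for all $j$},\ w(\fa)\ge m\}.
\end{split}
\end{equation}

The next lemma plays the role of Fubini's theorem. Let $\varpi\colon M\to M'$ be a projection $O^a\times O^b\to O^b$ or a truncation $W(O)\to W(O/t^l)$. In the second case, a cylinder in $M'$ means a constructible set.

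\begin{lemma}\label{lem:fubini}
Let $C_m\subset M$ be cylinders for $m\in\bN$ and let $r\in\bQ$. For $y\in M'$, let $\mu_y$ be the infimum over $m$ of $\codim_{\varpi^{-1}(y)}(C_m\cap\varpi^{-1}(y))-rm$. Then for a cylinder $B\subset M'$,
\[
\inf_m\bigl(\codim(C_m\cap\varpi^{-1}B)-rm\bigr)=\inf_{B',c}(\codim B'+c),
\]
where $B'\subset B$ is a non-empty cylinder on which $\mu_y\le c$. In particular, the left-hand side depends only on $B$ and the function $y\mapsto\mu_y$.
\end{lemma}

\begin{proof}
Stratifying $B$ by the codimension of the fibres of $C_m$ gives the inequality $\ge$. Conversely, suppose that $\mu_y\le c$ on $B'$. As $r$ is rational, $B'$ is the union of the cylinders $B'_m\subset B'$ over which the fibres of $C_m$ have codimension at most $rm+c$. Finitely many of them cover $B'$, so one has the same codimension as $B'$. This gives the inequality $\le$.
\end{proof}

We need a description of sections by a resolution over $O$. Let $h$ be a non-zero function on an irreducible smooth affine $O$-scheme $W$. Take a log resolution $W'\to W$ of $\dv(th)$ which is isomorphic outside this divisor \cite{Te}. Let $S_i$ be the components of $\dv_{W'}h$ which are flat over $O$, and let $A_i$ be the log discrepancy of $S_i$ over $W_K$. The divisors $S_i$ stratify the smooth locus of the special fibre of $W'$ into finitely many connected strata $T$. For a tuple $\nu$ of positive integers indexed by the $S_i$ containing $T$, let $C(T,\nu)\subset W(O)$ be the image of the set of sections through $T$ which have order $\nu_i$ along $S_i$.

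\begin{lemma}\label{lem:monomial}
The sets $C(T,\nu)$ are irreducible cylinders, and each set $\{\ord h<l\}$ is a finite union of them. Moreover\textup{:}
\begin{enumerate}
\item $\codim C(T,\nu)=c_T+\sum_i\nu_iA_i$, and a factor $g$ of $h$ has constant order $c_T(g)+\sum_i\nu_i\ord_{S_i}g$ on $C(T,\nu)$, where $c_T$ and $c_T(g)$ are independent of $\nu$.
\item The closure of $C(T,\nu)$ contains the image of a section which lies in every $S_i\supset T$.
\end{enumerate}
\end{lemma}

\begin{proof}
A section with $h\neq0$ lifts uniquely to $W'$. The lift lies in the smooth locus over $O$ because $W'$ is regular. At a point of $T$, equations $z_i$ of the divisors $S_i\supset T$ form part of a system of \'etale coordinates over $O$. The conditions $\ord z_i=\nu_i$ define an irreducible cylinder of codimension $\sum_i\nu_i$, whose closure contains sections with all $z_i=0$. The Jacobian has order $c_T+\sum_i\nu_i(A_i-1)$ on it. The assertions follow from the change of variables formula over $O$ \cite[lemma~9.2]{Lo}.
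\end{proof}

The codimension of $\{\ord h\ge l\}$ tends to infinity with $l$. Hence the sections with $h=0$ may be ignored in computing codimensions.

Finally we recall some model theory. \textit{Definable} means first-order definable, with parameters, in the valued field $K$ with a sort for its value group $\bZ$.

\begin{theorem}\label{thm:model}
\leavevmode
\begin{enumerate}
\item\label{itm:linear} Definable subsets of $\bZ^a$ are Presburger sets. In particular, a definable function $\bN\to\bN$ grows at most linearly.
\item\label{itm:balls} For a definable set $S\subset K$, there is a finite set $F\subset K$ such that every ball disjoint from $F$ is contained in $S$ or disjoint from $S$.
\item\label{itm:constructible} If $S\subset O^a$ is definable with parameters in $k$, then its image in $(O/t^l)^a$ is constructible.
\item\label{itm:AKE} A henselian valued field extension of $K$ with residue field $k$ is an elementary extension if its value group is an elementary extension of $\bZ$.
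\end{enumerate}
\end{theorem}

The first three items follow from Pas's cell decomposition and quantifier elimination \cite{Pa}; see also \cite{CHR} for the second and \cite[section~2]{DL} for the third. The last is the Ax--Kochen--Ershov theorem \cite{vdD}.

\section{Reduction to a bounded resolution}
We reduce Theorems~\ref{thm:main} and~\ref{thm:bound} to the following statement. A bounded sequence of divisors over varieties means a bounded sequence of prime divisors on birational models.

\begin{theorem}\label{thm:reduction}
Let $\pi_i\colon Z_i\to X_i\ni x_i$ be a bounded sequence of projective resolutions of normal affine varieties of dimension $n\ge2$, polarised by very ample divisors $H_i$ on $Z_i$. Assume that the reduced fibre $V_i=\sum_aV_{ia}$ over $x_i$ is a simple normal crossing divisor. Let
\[
\Gamma_i=\sum_jr_{ij}D_{ij}+\sum_ad_{ia}V_{ia},\qquad0<r_{ij}\le1,\quad d_{ia}\in\bR,
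\]
where $j$ and $a$ run over fixed finite sets and the $D_{ij}\not\subset V_i$ are prime divisors with $D_{ij}\cdot V_i\cdot H_i^{n-2}$ bounded. Suppose that all coefficients are non-decreasing in $i$ and that $\mld_{V_i}(Z_i,\Gamma_i)\ge0$. Then along a subsequence, these minimal log discrepancies are non-increasing and are computed by a bounded sequence of divisors.
\end{theorem}

\begin{lemma}\label{lem:reduction}
Theorem~\textup{\ref{thm:reduction}} implies Theorems~\textup{\ref{thm:main}} and~\textup{\ref{thm:bound}}.
\end{lemma}

\begin{proof}
We may assume that $X$ is affine of dimension $n\ge2$. We construct a resolution $\pi\colon Z\to X$ and a finite set $F\subset X$. If $X$ is a threefold, we first blow up an ideal sheaf, cosupported in the singular locus, which gives the minimal resolution at the generic points of the singular curves. Otherwise we do nothing. The result is smooth outside the fibres over a finite set $F$. Enlarge $F$ so that it contains the cosupport of $\fb$, the points to which a divisor is contracted, and the point $x$ of Theorem~\ref{thm:bound}. Further blow-ups over $F$ yield a smooth $Z$ on which $\pi^{-1}(F)$ is a simple normal crossing divisor and $\fb\sO_Z$ is invertible.

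For a pair $(X,\Delta)$ with $\Delta\in I$, write
\[
\pi^*(K_X+\Delta)=K_Z+\pi_*^{-1}\Delta+\sum_be_bE_b+\sum_av_aV_a,
\]
where the $E_b$ are contracted to curves and the $V_a$ to points. The $E_b$ occur only for threefolds. We shall use the fact that if a negative definite matrix $M$ has non-negative off-diagonal entries, then $-M^{-1}$ has non-negative entries and positive diagonal.

Let $C_b$ be the intersection of $E_b$ with the pull-back of a general hyperplane section of $X$. These complete curves avoid the $V_a$, and $C_b$ has non-negative intersection with every prime divisor other than $E_b$. They are exceptional curves on a surface, so $M_1=(E_b\cdot C_{b'})$ is negative definite. By minimality $K_Z\cdot C_b\ge0$. The equality
\[
(e_b)_b=-M_1^{-1}\bigl((K_Z+\pi_*^{-1}\Delta)\cdot C_b\bigr)_b
\]
shows that $\Theta=\pi_*^{-1}\Delta+\sum_be_bE_b$ is effective, with coefficients in a fixed DCC set $I'\subset\bR_{>0}$. In the same way, for $C_a=V_a\cdot H^{n-2}$ with $H$ very ample on $Z$, the matrix $M_0=(V_a\cdot C_{a'})$ is negative definite and
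\begin{equation}\label{eqn:vertical}
(v_a)_a=-M_0^{-1}\bigl((K_Z+\Theta)\cdot C_a\bigr)_a.
\end{equation}
Thus the numbers $d_a=v_a-s\ord_{V_a}\fb$ with $s\in J$ lie in a fixed DCC subset of $\bR$. The sub-pair $(Z,\Theta+\sum_ad_aV_a)$ has the same log discrepancies as $(X,\Delta,\fb^{-s})$.

Let $x\in F$ and suppose that $\mld_x(X,\Delta,\fb^{-s})\ge0$. Keep only the $V_a$ over $x$, and discard the components of $\Theta$ which do not meet them. Then all remaining coefficients are at most one. Since $J$ is bounded above, so are the $v_a$. By \eqref{eqn:vertical}, the numbers $\Theta\cdot C_a$ are bounded. Hence the number of components of $\Theta$ and their degrees on the $V_a$ are bounded. Every sequence of such data therefore has a subsequence to which Theorem~\ref{thm:reduction} applies. This proves Theorem~\ref{thm:bound}, and the ACC at the points of $F$.

In particular the ACC holds for pairs at the origin of $\bA^n$. It follows for pairs at all closed points $z$ of all smooth $n$-folds. Indeed, a non-negative minimal log discrepancy is unchanged if each component $D$ is replaced by $\sO(-D)+\fm_z^l$ with $l$ large. One transports these ideals to $\bA^n$ by \'etale coordinates and takes general members. The case of a non-closed point $\zeta$ reduces to this by the formula $\mld_\zeta=\mld_z-\dim\overline{\{\zeta\}}$ for general $z\in\overline{\{\zeta\}}$. For $\eta\notin F$, a non-negative $\mld_\eta(X,\Delta,\fb^{-s})$ equals $\mld_\zeta(Z,\Theta)$ for some $\zeta$ above $\eta$. This proves Theorem~\ref{thm:main} for fixed $(X,\fb)$.

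Finally consider a sequence in a bounded family. After passing to a subsequence, we may assume that it is dense in an irreducible base. Carry out the construction on the geometric generic fibre and spread it out over a dominant quasi-finite cover of the base. For infinitely many terms we obtain a bounded sequence of resolutions with the same intersection numbers and the same orders of $\fb$. The argument above applies to it without change.
\end{proof}

\section{The generic limit along a fibre}
In this section we deduce Theorem~\ref{thm:reduction} from Theorem~\ref{thm:adic}. We use the generic limit of de Fernex and Musta\c{t}\u{a} \cite{dFM} and Koll\'ar \cite{Ko}, taken along a projective fibre in place of a point.

Keep the notation of Theorem~\ref{thm:reduction}. The vectors $u_i=((r_{ij})_j,(d_{ia})_a)$ increase to a limit $u_\infty$, because all their entries are at most one. Choose a compact rational box $Q$ which contains them and on which $0\le r_j\le1$. For $u=((r_j),(d_a))\in Q$, put
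\[
\psi_i(u)=\mld_{V_i}\Bigl(Z_i,\sum_jr_jD_{ij}+\sum_ad_aV_{ia}\Bigr).
\]
Define $\psi_{i,l}(u)$ in the same way with $D_{ij}$ replaced by the ideal sheaf
\[
\fa_{ijl}=\sO_{Z_i}(-D_{ij})+\sO_{Z_i}(-lV_i).
\]
These functions are concave and non-increasing in every entry of $u$, and $\psi_i\le\psi_{i,l}$.

\begin{lemma}\label{lem:truncate}
For every rational $u\in Q$, there is an integer $l(u)$ such that $\psi_{i,l}(u)=\psi_i(u)$ for all $i$ and all $l\ge l(u)$.
\end{lemma}

\begin{proof}
It suffices to prove the equality on small affine open subsets of $Z_i$. Let $f_j$ and $v$ be equations of $D_{ij}$ and $V_i$ there. Since $r_j\le1$, Bertini's theorem on a log resolution shows that we may replace $\fa_{ijl}$ by a general member $g_j=f_j+\lambda_jv^l$. Take a common denominator $N$ of the $r_j$ and a positive integer $c$ with all $d_a\ge-c$. Apply Theorem~\ref{thm:adic} to the divisor $cV_i$, the exponent $1/N$ and the functions $\prod_jf_j^{Nr_j}$ and $\prod_jg_j^{Nr_j}$.
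\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{thm:reduction}} from Theorem~\textup{\ref{thm:adic}}]
Fix a non-principal ultrafilter on the indices, to which the words \textit{almost all} refer. Let $k^*$ be the ultrapower of $k$. A sequence of $k$-points of a scheme of finite type defines a $k^*$-point. Thus our sequence defines $Z^*\to X^*\ni x^*$ and $V^*$ over $k^*$. Conversely, an object of finite type over $k^*$, such as a log resolution, specialises for almost all $i$ with the same numerical data.

For fixed $j$ and $l$, the subschemes $D_{ij}\cap lV_i$ form a bounded sequence. Indeed, the effective divisors $D_{ij}|_{V_{ia}}$ have bounded degree and so are bounded. Filtering $\sO_{lV_i}$ by line bundles on the $V_{ia}$, one sees that only finitely many Hilbert polynomials occur. Hence the $\fa_{ijl}$ define an ideal sheaf $\fa^*_{jl}$ on $Z^*$. Let $\hat\psi_l$ be the corresponding function on $Q$. Specialising a log resolution, we have for each $l$
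\begin{equation}\label{eqn:special}
\psi_{i,l}=\hat\psi_l\quad\text{on $Q$ for almost all $i$}.
\end{equation}

Let $\hat Z$ be the base change of $Z^*$ to the completed local ring of $X^*$ at $x^*$. By Grothendieck's existence theorem, the compatible system $(\fa^*_{jl})_l$ comes from an ideal sheaf $\hat\fa_j$ on $\hat Z$. It is non-zero, being trivial at the generic points of $V^*$. The scheme $\hat Z$ is regular and excellent, so log resolutions and log discrepancies are available \cite{dFEM}, \cite{Te}. The function $\hat\psi$ attached to the $\hat\fa_j$ equals $\inf_l\hat\psi_l$. A log resolution shows that $P=\{\hat\psi\ge0\}$ is a rational polytope, on which $\hat\psi$ is the minimum of finitely many rational affine functions. These are the log discrepancies of divisors over $V^*$. Hence $\hat\psi_{l_0}=\hat\psi$ on $P$ for some $l_0$.

For each $l$, the closed set $\{\hat\psi_l\ge0\}$ contains almost all $u_i$ by \eqref{eqn:special}, and thus contains $u_\infty$. So $u_\infty\in P$, and by monotonicity all $u_i$ lie in $P$.

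For rational $u$, Lemma~\ref{lem:truncate} and \eqref{eqn:special} show that $\hat\psi_l(u)$ is independent of $l\ge l(u)$, and that $\psi_i(u)=\hat\psi(u)$ for almost all $i$. Subdivide $P$ into finitely many rational polytopes on which $\hat\psi$ is affine, and apply this to their vertices. Concavity gives $\psi_i\ge\hat\psi$ on $P$ for almost all $i$. Consequently
\[
\psi_i(u_i)=\psi_{i,l_0}(u_i)=\hat\psi(u_i)
\]
for almost all $i$. The last term is non-increasing in $i$. The middle term is computed by a divisor on the specialisation of a fixed log resolution of the $\fa^*_{jl_0}$, and this divisor also computes $\psi_i(u_i)$.
\end{proof}

\section{Contact loci in a family of polynomials}
Fix a positive rational number $r$. For $f\in R_n=k[x_1,\ldots,x_n][[t]]$, put
\[
C_m(f)=\{x\in O^n\mid\ord f(x)\ge m\},\qquad\mu(f)=\inf_{m\ge0}(\codim C_m(f)-rm).
\]
For $b\in\bN^n$ we write $\mu_b(f)=\mu(f(t^{b_1}x_1,\ldots,t^{b_n}x_n))$. The superscript $[d]$ denotes the substitution $t\mapsto t^d$ in the coefficients.

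\begin{definition}
For a positive integer $e$, we say that $f$ is \textit{$e$-bounded} if $\mu(f^{[d]})\ge-de$ for all $d\ge1$.
\end{definition}

If $f$ is $e$-bounded, then $f^{[d]}$ is $de$-bounded and $f(t^{b_1}x_1,\ldots,t^{b_n}x_n)$ is $(e+\sum_ib_i)$-bounded. Translation by a point of $O^n$ preserves $e$-boundedness.

\begin{lemma}\label{lem:valuative}
The function $f$ is $e$-bounded if and only if
\[
A(w)+(e-1)w(t)\ge r\,w((f,t^L))
\]
for all $L\ge1$ and all valuations $w$ on $\bA^{n+1}$, where $(f,t^L)$ is regarded as an ideal in $k[x,t]$. In this case, $f(x_1,\ldots,x_p,y)$ is $e$-bounded for very general $y\in k^{n-p}$.
\end{lemma}

\begin{proof}
Every power series of order $d\ge1$ is carried to $t^d$ by an automorphism of $O$. Hence for $m\le Ld$, the arcs in $\bA^{n+1}$ with order $d$ along $t$ and order at least $m$ along $(f,t^L)$ form a cylinder of codimension $d+\codim C_m(f^{[d]})$. The criterion now follows from \eqref{eqn:ELM}. For each $L$, it passes to the general fibre of the projection to $\bA^{n-p}$ by generic smoothness on a log resolution.
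\end{proof}

\begin{lemma}\label{lem:finite}
Let $g\in O[x_1,\ldots,x_p]$. If the log canonical threshold of $g$ on $\bA^p_K$ is at least $r$ at every point of $O^p$, then $\mu(g)$ is finite. Otherwise $\mu(g^{[d]})=-\infty$ for some $d$.
\end{lemma}

\begin{proof}
The zero function has threshold zero by convention, and $\mu(0)=-\infty$. For $g\neq0$, Lemma~\ref{lem:monomial} with $h=g$ gives
\[
\mu(g)=\inf_{T,\nu}\Bigl(c_T-rc_T(g)+\sum_i\nu_i(A_i-r\ord_{S_i}g)\Bigr).
\]
Every $S_i$ which occurs contains a section, so its centre contains a point of $O^p$. This proves the first assertion. In the second case, a log resolution over $K$ has a divisor of negative log discrepancy with a point above $O^p$ defined over some $k((t^{1/d}))$. After base change, extend this resolution to one over $k[[t^{1/d}]]$. The point gives a section, so the divisor contains a stratum $T$. Letting its $\nu_i$ grow, we obtain $-\infty$.
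\end{proof}

Now let $G(x,s)$ be a polynomial over $O$ in $x=(x_1,\ldots,x_p)$ and parameters $s=(s_1,\ldots,s_N)$. We write $G_s$ for $G(x,s)$ with $s\in O^N$ fixed.

\begin{lemma}\label{lem:definable}
The codimension of $\{x\in O^p\mid\ord x_i\ge b_i,\ \ord G(x,s)\ge m\}$ is a definable function of $(s,b,m)$. Hence so is $\mu_b(G_s)$, after clearing the denominator of $r$. The only parameters needed are the coefficients of $G$.
\end{lemma}

\begin{proof}
The codimension of a cylinder in $O^{p-1}\times O$ is the minimum of $j+\codim S_j$, where $S_j\subset O$ is the set over which the fibre has codimension $j$. By induction on $p$, it suffices to express the inequality $\codim S\le j$ by a first-order condition, for a definable cylinder $S\subset O$.

We claim that it holds if and only if some ball $a+t^jO$ contains infinitely many balls $a'+t^{j+1}O$ lying in $S$. Sufficiency follows from constructibility. If the condition fails, take $F$ as in Theorem~\ref{thm:model}(\ref{itm:balls}). Then $S$ meets only those balls $a+t^jO$ which meet $F$, and in each of them it meets only finitely many balls $a'+t^{j+1}O$. So $\codim S>j$. The condition is first-order because a constructible subset $\Lambda\subset k$ is infinite exactly when $\Lambda-\Lambda=k$.
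\end{proof}

\begin{proposition}\label{prp:constant}
If $\mu(G_{s_0})$ is finite, then $\mu(G_s)$ is constant on a $t$-adic neighbourhood of $s_0\in O^N$.
\end{proposition}

\begin{proof}
The value $\mu_0=\mu(G_{s_0})$ is attained at some $m$, and $\mu(G_s)\le\mu_0$ whenever $s\equiv s_0$ modulo $t^m$. Suppose that the definable set $\Sigma=\{s\mid\mu(G_s)<\mu_0\}$ accumulates at $s_0$.

We first select a curve. Let $K_1$ be the algebraic closure of $K(u)$ in $\bigcup_jK((u^{1/j}))$, equipped with the composite of the $u$-adic and $t$-adic valuations. It is henselian with residue field $k$. Its value group is the lexicographic product $\bQ\times\bZ$, an elementary extension of $\bZ$. By Theorem~\ref{thm:model}(\ref{itm:AKE}), there is $\sigma\in\Sigma(K_1)$ such that $\sigma-s_0$ has positive $u$-adic order. After replacing $u$ by a root of it, $\sigma$ is a tuple of algebraic power series in $u$ with constant term $s_0$. After rescaling $u$ by a power of $t$, it is a tuple of regular functions on an affine scheme $Y$ \'etale over $\bA^1_O$, which has a section over $u=0$ and no other point over $u=t=0$. By Hensel's lemma, $u\mapsto\sigma(u)$ is a definable map on $tO$.

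Let $S=\{u\in tO\mid\sigma(u)\in\Sigma\}$. The element $u\in K_1$ belongs to $S(K_1)$. So does $\lambda u$ for every $\lambda\in k^\times$, since $u\mapsto\lambda u$ extends to an automorphism of the valued field $K_1$ over $K$. By Theorem~\ref{thm:model}(\ref{itm:balls}), $S$ is invariant under multiplication by $1+tO$ near zero. Hence $S(K_1)$ contains all elements of the same value as $u$. Returning to $K$, we find arbitrarily large integers $\rho$ such that
\[
\mu(G_{\sigma(u)})<\mu_0\quad\text{for all $u\in O$ of order $\rho$}.
\]

Apply Lemma~\ref{lem:monomial} to $W=\bA^p\times Y$ and $h=uG(x,\sigma)$, which is non-zero because $\mu_0$ is finite. Take $\rho$ as above, positive and greater than all $c_T(u)$. The values of $\mu$ are discrete, so Lemma~\ref{lem:fubini} yields a cylinder $C=C(T,\nu)$ on which $\ord u=\rho$ and $\ord G(x,\sigma)=m$, with
\[
\codim C-rm<\mu_0+\rho.
\]
Since $\rho>c_T(u)$, the function $u$ vanishes on some $S_i\supset T$. Thus the closure of $C$ contains a section with $u=0$.

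For large $L$, let $\bar C$ be the closure of the image of $C$ in $W(O/t^L)$. It is irreducible of dimension $(p+1)L-\codim C$. The locus $u=0$ in $\bar C$ is non-empty and is defined by $L-\rho$ equations. By the principal ideal theorem, it has dimension at least $pL-\codim C+\rho$. It consists of jets $x$ with $\ord G_{s_0}(x)\ge m$. Therefore $\mu_0\le\codim C-\rho-rm$, a contradiction.
\end{proof}

Assume from now on that $G$ has coefficients in $k$. The log canonical threshold of $G(\,\cdot\,,s)$ at $x$ is a lower semi-continuous function on $\bA^p\times\bA^N$ which takes finitely many values \cite[section~9.5]{Lz}. Let $W_G$ be the closed set where it is less than $r$, and let $I_G$ be the ideal of $W_G$. When $p=0$, this is the zero set of $G$. For $s\in O^N$, put
\[
\delta(s)=\sup_{x\in O^p}\ord I_G(x,s).
\]

\begin{proposition}\label{prp:linear}
There is a positive integer $C$, depending only on $G$ and $r$, such that the following hold for all integers $q\ge1$.
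\begin{enumerate}
\item\label{itm:radius} If $\delta(s)\le q$ and $s'\equiv s$ modulo $t^{Cq}$, then $\mu_b(G_{s'})=\mu_b(G_s)$ for all $b\in\{0,\ldots,q\}^p$.
\item\label{itm:distance} If $G_s$ is $q$-bounded, then $\delta(s)\le Cq$.
\end{enumerate}
\end{proposition}

\begin{proof}
(\ref{itm:radius}) The set $\{\delta\le q\}$ is a cylinder, as its complement is the projection of one. Let $U_l$ be the set of $s$ such that all these functions $\mu_b$ are constant on $s+t^lO^N$. It is a cylinder by Lemma~\ref{lem:definable} and Theorem~\ref{thm:model}(\ref{itm:constructible}). By Lemma~\ref{lem:finite} and Proposition~\ref{prp:constant}, the increasing sequence of the $U_l$ covers $\{\delta\le q\}$. Hence a single $U_l$ covers it. The least such $l$ is a definable function of $q$, and so grows at most linearly by Theorem~\ref{thm:model}(\ref{itm:linear}).

(\ref{itm:distance}) We may assume that $W_G\neq\emptyset$. Choose positive rational numbers $\alpha$ and $\beta$ such that $\alpha+\beta<r$ and $\alpha$ exceeds all thresholds on $W_G$. Fix an integer $c\ge2/\beta$. By Greenberg's theorem \cite{Gr}, there is $C_0$ such that every $O$-point with $\ord I_G\ge C_0j$ is congruent modulo $t^j$ to a point of $W_G(O)$, for all $j\ge1$. Suppose that $\delta(s)\ge C_0cq$. We obtain $(x',s')\in W_G(O)$ with $s'\equiv s$ modulo $t^{cq}$.

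By Lemma~\ref{lem:valuative}, $t^q$ belongs to the multiplier ideal $\sJ((G_s,t^{cq})^{\alpha+\beta})$ on $\bA^{p+1}$. For $L\ge cq$ we have $(G_s,t^{cq})=(G_{s'},t^L)+(t^{cq})$. Musta\c{t}\u{a}'s summation theorem \cite[theorem~9.5.26]{Lz} gives
\[
t^q\in\sJ((G_{s'},t^L)^\alpha)+\sJ((t^{cq})^\beta)\subset\sJ((G_{s'},t^L)^\alpha)+(t^{2q}).
\]
The ideal $\sJ((G_{s'},t^L)^\alpha)$ contains a power of $t$, and hence it contains $t^q$. This holds for all large $L$. By Lemma~\ref{lem:valuative}, $G_{s'}$ is $(q+1)$-bounded with respect to the exponent $\alpha$. As its threshold at $x'$ is less than $\alpha$, this contradicts Lemma~\ref{lem:finite}.
\end{proof}

\section{Elimination of variables}
We now remove the bound on the degree. The linear dependence on $e$ below is what allows the negative part in Theorem~\ref{thm:adic}.

\begin{theorem}\label{thm:uniform}
There is an integer $l$, depending only on $n$ and $r$, such that $\mu(f)=\mu(g)$ whenever $f\in R_n$ is $e$-bounded and $g\equiv f$ modulo $t^{le}$.
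\end{theorem}

\begin{proof}
Put $\tau=t^e$. A \textit{constant} means a positive integer depending only on $n$ and $r$. For $0\le p\le n$, we split the variables as $x=(x_1,\ldots,x_p)$ and $y=(x_{p+1},\ldots,x_n)$, and put
\[
f_p=f(\tau x_1,\tau^2x_2,\ldots,\tau^px_p,\tau^py).
\]
Given $G\in k[x,s]$ and a constant $c$, a \textit{model} of $f_p$ consists of a tuple $s$ in $k[y][[t]]$ and elements $P_1,\ldots,P_p$ of $R_n$ with the following properties.
\begin{enumerate}
\item[(a)] For all $d\ge1$, $y\in O^{n-p}$ and $b\in\{0,\ldots,nde\}^p$,
\[
\mu_b\bigl(f_p^{[d]}(\,\cdot\,,y)\bigr)=\mu_b\bigl(G(\,\cdot\,,s^{[d]}(y))\bigr).
\]
\item[(b)] $P_j$ is a monic polynomial in $x_j$ of degree at most $c$ over $k[x_{j+1},\ldots,x_n][[t]]$, and $\tau^cP_j$ belongs to the ideal $\fa=I_G(x,s)R_n$.
\end{enumerate}
We prove the following by induction on $p$.

\textit{There are $G$ and $c$, depending only on $n$, $r$ and $p$, such that if $f$ is $e$-bounded and $g\equiv f$ modulo $\tau^l$ with $l>c$, then after a $k$-linear change of coordinates, $f_p$ and $g_p$ have models which are congruent modulo $\tau^{l-c}$ and whose polynomials $P_j$ have the same degrees.}

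For $p=0$, take $G=s$ and the models $s=f$ and $s=g$. Assume the statement for $p$, and let $C$ be the integer in Proposition~\ref{prp:linear} for $G$. Substitute $\tau y$ for $y$ in all the data. This preserves (a) and (b), and turns $f_p$ into $f_{p+1}$ if $p<n$.

\textit{Step} 1. We construct an element $h\in\fa\cap k[y][[t]]$ which is not divisible by $t\tau^{c_1}$, where $c_1$ is a constant.

The rescaled function is $(n^2+1)e$-bounded. By Lemma~\ref{lem:valuative} and (a), so is $G(\,\cdot\,,s(y_0))$ for very general $y_0\in k^{n-p}$. The equations $P_j(x,y_0)=0$ have finitely many solutions $\xi$, all with coordinates in some $k[[t^{1/d}]]$. Proposition~\ref{prp:linear}(\ref{itm:distance}), applied after the substitution $[d]$, gives
\[
\ord I_G(\xi,s(y_0))\le C(n^2+1)e,
\]
where the order is normalised by $\ord t=1$. A general $k$-linear combination $\varphi$ of generators of $I_G$ satisfies the same inequalities.

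By Weierstrass division, $R_n/(P_1,\ldots,P_p)$ is free over $k[y][[t]]$ of rank at most $c^p$. Let $h_0$ be the determinant of multiplication by $\varphi(x,s)$ on it. Then $h_0$ lies in the ideal generated by $\varphi(x,s)$ and the $P_j$, so $h=\tau^ch_0$ lies in $\fa$. The value $h_0(y_0)$ is the product of the $\varphi(\xi,s(y_0))$ with multiplicities. Hence $\ord h(y_0)\le c_1e$ for a constant $c_1$. The same $\varphi$ gives an element $h'$ for $g$, congruent to $h$ modulo $\tau^{l-c}$.

\textit{Step} 2. Suppose that $p<n$ and $l>c+c_1$. We construct the models for $p+1$.

Write $h=t^ah_1$, where $a\le c_1e$ and $h_1$ has non-zero reduction $\bar h_1\in k[y]$. Because of the substitution $y\mapsto\tau y$, the terms of degree $j$ in $h$ are divisible by $\tau^j$. Thus $\deg\bar h_1\le c_1$. After a linear change of $y$, the Weierstrass preparation theorem expresses $h_1$ as a unit times a monic polynomial $P_{p+1}$ in $x_{p+1}$ of degree at most $c_1$. The element $h'$ has the same $a$ and the same $\bar h_1$. By uniqueness of the preparation modulo powers of $t$, its monic polynomial is congruent to $P_{p+1}$ modulo $\tau^{l-c-c_1}$.

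Put $c_2=c_1+n$ and $\Phi=\tau^{c_2}P_{p+1}$, which is a multiple of $\tau^nh$. Write $s=s_<+\tau^{Cc_2}s_>$, where $s_<$ collects the terms of degree less than $Cc_2$ in $y$. Let $\tilde s$ be obtained by replacing $s_>$ with its remainder on division by $P_{p+1}^C$. Then
\[
\tilde s=\sum_{j<Cc_2}s^{(j)}x_{p+1}^j,\qquad\tilde s\equiv s\mod\Phi^C,
\]
where the $s^{(j)}$ are tuples in $k[x_{p+2},\ldots,x_n][[t]]$. The corresponding tuples for $g$ are congruent to these modulo $\tau^{l-c-c_1}$. Define the new polynomial by
\[
G'\bigl(x,x_{p+1},(s^{(j)})_j\bigr)=G\Bigl(x,\sum_{j<Cc_2}s^{(j)}x_{p+1}^j\Bigr),
\]
with the $s^{(j)}$ regarded as parameters. We verify (a) and (b) for $f$. The verification for $g$ is identical.

Take $d\ge1$ and $y\in O^{n-p}$, and let $q=\ord\Phi^{[d]}(y)$. Then $q\ge nde$, and $q\ge\delta(s^{[d]}(y))$ because $\Phi\in\fa$. If $q=\infty$, then $\tilde s^{[d]}(y)=s^{[d]}(y)$. Otherwise these tuples are congruent modulo $t^{Cq}$, and Proposition~\ref{prp:linear}(\ref{itm:radius}) applies. In either case (a) remains true with $\tilde s$ in place of $s$. Lemma~\ref{lem:fubini}, applied to the variable $x_{p+1}$, gives (a) for $G'$.

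Since $\Phi\in t\fa$, Nakayama's lemma shows that $I_G(x,\tilde s)R_n=\fa$. The log canonical threshold does not increase on restriction to a hyperplane. Hence the substitution defining $G'$ maps $W_{G'}$ into $W_G$, and carries $I_G^{c_3}$ into $I_{G'}$ for a constant $c_3$. After enlarging $c$, the polynomials $P_1^{c_3},\ldots,P_{p+1}^{c_3}$ satisfy (b). This completes the induction.

\textit{Step} 3. For $p=n$, Step~1 gives $\delta(s)\le c_1e$. Take $l=c+C(c_1+n)$. Proposition~\ref{prp:linear}(\ref{itm:radius}) and (a), with $d=1$ and $b_j=(n-j)e$, yield
\[
\mu(f(\tau^nx))=\mu(g(\tau^nx)).
\]
This equality is independent of the linear coordinates. Applying it to translates, we obtain $\mu(f(\gamma+\tau^nx))=\mu(g(\gamma+\tau^nx))$ for all $\gamma\in O^n$. The theorem follows from Lemma~\ref{lem:fubini} for the truncation modulo $\tau^n$.
\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{thm:adic}}]
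We may assume that $Z$ is affine and has \'etale coordinates. There is nothing to prove if both sides are $-\infty$, so assume by symmetry that $\mld_V(Z,B+r\dv f)\ge0$. Write $V=\sum_av_aV_a$ and $B=\sum_ab_aV_a$. For a non-zero tuple $\nu$ of non-negative integers, let $M_\nu$ be the set of arcs with order $\nu_a$ along $V_a$ for all $a$. By \eqref{eqn:ELM},
\[
\mld_V(Z,B+r\dv f)=\inf_{\nu,m}\Bigl(\codim(M_\nu\cap\{\ord f\ge m\})-rm-\sum_ab_a\nu_a\Bigr),
\]
and likewise for $g$.

Fix $\nu$ and put $e=\sum_av_a\nu_a\ge1$. For $\gamma\in M_\nu$, the arcs congruent to $\gamma$ modulo $t^{e+1}$ are written in coordinates as $\gamma+t^{e+1}x$ with $x\in O^n$. They all lie in $M_\nu$. Taylor expansion defines elements $f_\gamma(x)=f(\gamma+t^{e+1}x)$ and $g_\gamma(x)$ of $R_n$, which are congruent modulo $t^{le}$.

The arcs $\gamma^{[d]}+t^{d(e+1)}x$ with $x\in C_m(f_\gamma^{[d]})$ lie in $M_{d\nu}$. Our assumption therefore gives
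\[
nd(e+1)+\codim C_m(f_\gamma^{[d]})-rm\ge d\sum_ab_a\nu_a\ge-de.
\]
Thus $f_\gamma$ is $(2n+1)e$-bounded. If $l$ is $2n+1$ times the integer in Theorem~\ref{thm:uniform}, then $\mu(f_\gamma)=\mu(g_\gamma)$ for all $\gamma\in M_\nu$. By Lemma~\ref{lem:fubini}, the infima over $m$ for $f$ and for $g$ agree for every $\nu$.
\end{proof}

This completes the proofs of Theorems~\ref{thm:main} and~\ref{thm:bound}.

\section{Negative parts of positive dimension}
It remains to show that the ACC fails as soon as the negative part is not isolated. The boundary below follows the cosupport of $\fb$ to a high order and then separates from it.

\begin{proof}[Proof of Theorem~\textup{\ref{thm:sharp}}]
One implication is contained in Theorem~\ref{thm:main}. For the other, let $Y$ be a component of the cosupport of $\fb$, of dimension $q\ge1$ and codimension $p\ge1$. Let $\beta\ge1$ be the order of $\fb$ along $Y$. At a general point $x\in Y$, take coordinates $y_1,\ldots,y_p,z_1,\ldots,z_q$ with $Y=(y=0)$. Then $\fb\subset(y)^\beta$ near $x$, and $\fb$ contains an element $\sum_{|\alpha|=\beta}b_\alpha y^\alpha$ such that $\sum_\alpha b_\alpha(x)c^\alpha\neq0$ for some $c\in k^p$.

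For an integer $M>1/(s\beta)$, put
\[
y'=y-z_1^Mc,\qquad\fa_M=(y')+\fm_x^{M+1},\qquad\rho_M=p+s\beta-\frac{s\beta-1/M}{M+1}.
\]
Let $w$ be a valuation centred at $x$, with $e=w(\fm_x)$ and $j=w((y'))\ge e$. Then $A(w)\ge qe+pj$ and $w(\fb)\ge\beta\min\{j,Me\}$. So the log discrepancy of $w$ with respect to $\fa_M^{\rho_M}\fb^{-s}$ is at least
\[
qe+pj+s\beta\min\{j,Me\}-\rho_M\min\{j,(M+1)e\}.
\]
As a function of $j$, this exceeds $qe$ on $[e,Me]$, decreases on $[Me,(M+1)e]$ and increases afterwards. Its minimum is $e(q-1/M)$. The monomial valuation with $w(y'_i)=M+1$ and $w(z_i)=1$ has $w(\fb)=\beta M$ by the choice of $c$, and it attains this minimum with $e=1$. Hence
\[
\mld_x(X,\fa_M^{\rho_M}\fb^{-s})=q-1/M.
\]

Fix an integer $N\ge p+s\beta$, and let $\Delta_M$ be $\rho_M/N$ times the sum of the divisors of $N$ general members of $\fa_M$. Then $\mld_x(X,\Delta_M,\fb^{-s})=q-1/M$, which increases strictly with $M$. The coefficients $\rho_M/N$ converge to $(p+s\beta)/N$ from below, so they form a DCC set.
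\end{proof}

\end{document}
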